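# The limit distribution of the least squares estimator in bivariate isotonic regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pointwise rate and limit law of the least squares estimator of a bimonotone regression function under random design. The rate is $n^{-1/4}(\log n)^{-1/8}$, strictly faster than the rate $n^{-1/4}$ of the block estimator. The limit is a universal law: the height of a confined curve maximizing a white-noise action. To construct it, we show that the small-scale cutoff in this variational problem can be removed.

## 1. Introduction

We observe $Y_i=f(X_i)+\sigma\varepsilon_i$, $i\le n$, where $f$ is coordinatewise nondecreasing on $[0,1]^d$. The least squares estimator (LSE) $\hat f_n$ is any coordinatewise nondecreasing minimizer of $\sum_i(Y_i-\hat f_n(X_i))^2$.

**Previous results.** For $d=1$, the error at a point where $f'>0$ has order $n^{-1/3}$ and a Chernoff limit (Brunk [3]). Anevski and Pastukhov [1] found the limit law on a fixed countable pre-ordered set, and pointed out how the continuous problem differs. For $d\ge2$, global risk bounds that are sharp up to logarithms are due to Chatterjee, Guntuboyina and Sen [4] and Han, Wang, Chatterjee and Samworth [9]. For $d=2$ they give $L^2$ error $n^{-1/4}$ times a positive power of $\log n$.

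Han and Zhang [10] obtained pointwise limits for a substitute, the max-min block estimator. Its rate is $n^{-1/4}$ when $d=2$ and both partial derivatives are positive, and this rate is locally asymptotically minimax. They remark that "it is hard to expect a limiting distribution theory for the LSE". Bagchi and Dhar [2] propose a limit theory based on a multivariate convex minorant, which we do not use. To our knowledge, neither the rate nor the limit below has appeared before.

**Assumptions.** Let $d=2$, $\sigma>0$ and $x_0\in(0,1)^2$.

* **(A1)** The $X_i$ are i.i.d. with a density $q$ bounded away from $0$ and $\infty$. The $\varepsilon_i$ are i.i.d. and independent of the $X_i$, with mean $0$, variance $1$ and all moments finite.
* **(A2)** For some $\nu\in(0,1]$ and $b_1,b_2>0$,
$$f(x)=f(x_0)+b\cdot(x-x_0)+O(|x-x_0|^{1+\nu}),\qquad q(x)=q(x_0)+O(|x-x_0|^\nu).$$

**The limit.** Let $W$ be white noise on $\mathbb R^2$. We call the coordinates $(s,y)$ time and height. For a function $\gamma$ on a time interval, put
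$$\chi_\gamma(s,y)=1_{y<\gamma(s)}-1_{y<0},\qquad W(\gamma)=\int\chi_\gamma\,dW,\qquad H^0(\gamma)=W(\gamma)-\tfrac12\int\gamma'^2 .$$
A *polygon of mesh $\eta$* is a continuous function that is affine between consecutive points of $\eta\mathbb Z$. Throughout, $N,K,\eta$ and the fixed parameter $A$ are powers of two.

Let $F^N_I(x,y)$ be the maximum of $H^0$ over polygons of mesh $1/N$ on $I$ with end values $x,y$. Otto and Palmieri [12] showed that
$$\alpha=\lim_{N\to\infty}\mathbb EF^N_{[0,1]}(0,0)/\log N\in(0,\infty).$$
Let $\gamma_{N,A}$ maximize
$$W(\gamma)-\tfrac12\int_{-A}^A(\gamma'^2+\gamma^2)$$
over polygons of mesh $1/N$ vanishing at $\pm A$.

**Theorem 1.** *The limit $Z_A=\lim_N\gamma_{N,A}(0)$ exists in probability. As $A\to\infty$, $Z_A$ converges in law to a symmetric, nondegenerate variable $Z$. Under (A1) and (A2),*
$$\Big(\frac{n\,q(x_0)}{2\sigma^2b_1b_2}\Big)^{1/4}\Big(\frac{\alpha\log n}{3}\Big)^{1/8}\big(\hat f_n(x_0)-f(x_0)\big)\ \Rightarrow\ Z .$$

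In particular $n^{1/4}(\hat f_n(x_0)-f(x_0))\to0$ in probability, so at every such $f$ the LSE beats the block estimator by an unbounded factor. This is consistent with [10], whose lower bound is a worst case over perturbations of $f$ that vary with $n$. We do not treat lattice designs or $d\ge3$.

The proof needs a second new result, which answers the question of removing the cutoff raised in [12, §1.3].

**Theorem 2.** *For each dyadic interval $I$, the field $F_I^N-\mathbb EF_I^N(0,0)$ converges in probability, locally uniformly, to a continuous field $\mathcal F_I$ that is a function of $W$. The maximizing curves with given end values converge uniformly in probability.*

**Method and credits.** A level curve of $\hat f_n$ maximizes a noise sum minus a confining term. Optimizing over small scales gives the curve a stiffness of order $(\log n)^{3/4}$, which produces the logarithmic gain. Sections 2 and 3 show that the Gaussian problem forgets its small-scale structure. Section 4 shows that monotone curves in Poisson noise have the same limit. Section 5 treats the LSE.

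The shear argument in Lemmas 1 and 2 follows Dembin, Elboim, Hadas and Peled [6, 7]. Dyadic binning and bounds uniform in the end values appear in [12, 13]. Forcing an optimal path through a prescribed configuration is an idea of van den Berg and Kesten [15]. Gwynne and Miller [8] used a related idea to prove uniqueness of a scaling limit. Lemma 6 is a Poisson version of an inequality of Ivanisvili, van Handel and Volberg [11]. The recursion giving (4.5) parallels Cheng, Otto and Palmieri [5].

## 2. Column models

Write $\mathcal E(\gamma)=\frac12\int\gamma'^2$ and $\|X\|_*=\sup_{p\ge1}p^{-2/3}\|X\|_p$. This norm is equivalent to the Orlicz norm for $\exp(x^{3/2})$. Let $W_I(x,y)$ be $W$ evaluated on the chord over $I$ with end values $x,y$. For any such function $G_I(x,y)$, the notation $G_I(\gamma)$ means evaluation at the values of $\gamma$ at the ends of $I$. In Sections 2 and 3, $r$ and all intervals are dyadic.

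Summing $p$-th powers gives the following fact.

**(U)** Let $p\ge8$. If the supremum of $|G|$ on the unit square at each $z\in\mathbb Z^2$ has $L^p$ norm at most $k(1+|z|)^{1/2}$, then $\sup|G(x,y)|/(1+|x|+|y|)$ has $L^p$ norm at most $Ck$.

A *column model* consists of $W$ and continuous random functions $\xi_k:\mathbb R^2\to\mathbb R$, $k\in\mathbb Z$, such that:

* the pairs $(W|_{[k,k+1]\times\mathbb R},\xi_k)$ are i.i.d. up to time translation;
* $\sup_{[0,1]^2}|\xi_0|$ has all moments;
* the law of $\big(W_{[0,1]}(z+\cdot)-W_{[0,1]}(z),\ \xi_0(z+\cdot)\big)$ does not depend on $z\in\mathbb R^2$.

The action of a polygon of mesh $1$ is $H(\gamma)=H^0(\gamma)+\sum_k\xi_k(\gamma(k),\gamma(k+1))$. Let $F_I(x,y)$ be its maximum on $I$ with end values $x,y$. By (U), the maximum is attained and is continuous in $(x,y)$. The *deficit* of $\gamma$ on $I$ is $F_I(\gamma)-H(\gamma|_I)$. It increases with $I$. A *geodesic* is a path with deficit zero. Superscript $0$ refers to the model $\xi=0$ on the same $W$.

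The definition gives **shear invariance**: for each deterministic polygon $\varphi$,
$$\big((H+\mathcal E)(\varphi+\gamma)-W(\varphi)\big)_\gamma\overset d=\big((H+\mathcal E)(\gamma)\big)_\gamma,\tag{2.1}$$
jointly with the same identity for $H^0$. Put $\mu_r=\mathbb EF_{[0,r]}(0,0)$. Then
$$R_I(x,y)=F_I(x,y)-W_I(x,y)+\frac{(y-x)^2}{2|I|}-\mu_{|I|}$$
is centered and stationary in $(x,y)$, jointly with $R_I^0$. The model is *$C_0$-admissible* if
$$\Big\|\sup_{|x|,|y|\le r}|R_{[0,r]}(x,y)|\Big\|_*\le C_0r\qquad\text{for all }r\ge1.$$
Dividing time, height and action by the same number preserves the form of $H^0$. We call this *rescaling*, and use it to speak of column models of any mesh.

**Lemma 1 (stability).** *Let $Q$ be a nonnegative quadratic form, and let $\gamma^*$ maximize $H-Q$ on $J$ with given end values. For every grid time $s$ and $a>0$,*
$$\mathbb E\sup_\gamma\Big\{a|\gamma(s)-\gamma^*(s)|-\big[(H-Q)(\gamma^*)-(H-Q)(\gamma)\big]\Big\}\le a^2|J|.$$
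*In particular $\gamma^*$ is a.s. unique. Its law is that of the maximizer with zero end values plus the minimizer of $\mathcal E+Q$ with the given end values.*

*Proof.* Let $\varphi_a$ maximize $a\gamma(s)-\mathcal E(\gamma)-Q(\gamma)$. Substituting $\varphi_a+\gamma$ and using (2.1),
$$\Phi(a):=\max_\gamma\{(H-Q)(\gamma)+a\gamma(s)\}=P(a)+W(\varphi_a)+\Phi'_a.\tag{2.2}$$
Here $P$ is quadratic with leading coefficient at most $|J|/2$, and the law of $\Phi_a'$ does not depend on $a$. The supremum in the lemma is at most $\Phi(a)+\Phi(-a)-2\Phi(0)$, whose mean is at most $a^2|J|$. Letting $a\to0$ gives uniqueness. The substitution with $a=0$ gives the last claim. ∎

**Lemma 2.** *The model $\xi=0$ is admissible.*

*Proof.* Let $\gamma$ be the geodesic for $F=F_{[0,r]}$ with zero end values. Put $u=\max_s\|\gamma(s)\|_p$ and $v=\|F(0,0)-\mu_r\|_p$, both finite by (U). The gradient of $F(0,0)$ in $W$ is $\chi_\gamma$, so the Gaussian $L^p$ Poincaré inequality gives $v\le C\sqrt{pru}$. Also $a|\gamma(s)|\le\max_\pm\Phi(\pm a)-\Phi(0)$, so (2.2) gives
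$$u\le ar+C\sqrt{p/a}\,r+4v/a .$$
Taking $a=p^{1/3}$ yields $u\le Cp^{1/3}r$ and $v\le Cp^{2/3}r$.

We prove admissibility with constant $C_1M$ by induction on $r$. Here $C_1$ is a large constant and $M$ is a power of two, large in terms of $C_1$. Note that $R_{[0,1]}=0$. For $r\ge2$ put $\tau=\max(1,r/M)$ and
$$O(x')=\operatorname*{osc}_{|x|\le2r}(W_{[0,\tau]}+R_{[0,\tau]})(x,x').$$
This process is stationary. By induction, its supremum over an interval of length $r$ has $\|\cdot\|_*$ norm at most $Cr(1+C_1\log M)\le rM^{1/4}$. A union bound shows that $U=\sup_{x'}(O(x')-|x'|)_+$ satisfies $\|U\|_*\le CrM^{1/2}$. Define $U'$ likewise at the other end of $[0,r]$.

Let $|x|,|y|\le r$, and let a geodesic for $F(x,y)$ have height $x'$ at time $\tau$. Replace its first piece by a geodesic starting from $\pm2r$, with the sign of $x'$. The quadratic term improves by at least $|x'|-2Mr$. Doing the same at the other end gives
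$$F(x,y)\le\max F(\pm2r,\pm2r)+4Mr+U+U'.$$
Modifying the end pieces of $\gamma$ instead gives
$$F(x,y)\ge F(0,0)-(M+1)(|\gamma(\tau)|+|\gamma(r-\tau)|)-Mr-U-U'.$$
The bounds on $u,v$ and stationarity now give $\|\sup|R_{[0,r]}|\|_*\le C_2Mr$, with $C_2$ independent of $C_1$ and $M$. Take $C_1=C_2$. ∎

From here to the end of Section 3, models are $C_0$-admissible and constants may depend on $C_0$.

**Lemma 3 (regularity).** *Rescale an interval $J$ to unit length. There are a number $\mu$ and a variable $\Xi\ge1$, depending only on the strip over $J$ and with $\|\Xi\|_p\le C_p$, such that*
$$\Big|F_I(x,y)+\frac{(y-x)^2}{2|I|}-\mu|I|\Big|\le\Xi\,|I|^{1/3}(1+|x|+|y|)\tag{2.3}$$
*for all $x,y$ and all dyadic $I\subset J$ at least as long as the mesh. Consequently:*

*(a) A path with deficit at most $B$ differs from its chord by at most $C\sqrt{B+\Xi(1+\|\gamma\|_\infty)}$ in the Hölder norm $C^{1/2}$. If also $|\gamma|\le M$ at two times at least $1/M$ apart, then $\|\gamma\|_{C^{1/2}}$ is bounded by a polynomial in $M,B,\Xi$.*

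*(b) On $[-M,M]^2$, moving the end values by $\delta$ changes $F_J$ by at most $\delta/\eta+\eta^{1/3}$ times a polynomial in $M,\Xi$, for any $\eta$ between the mesh and $1/2$.*

*Proof.* Before rescaling, (U) gives
$$0\le\mu_{2r}-2\mu_r=\mathbb E\max_y\big\{(W+R)_{[0,r]}(0,y)+(W+R)_{[r,2r]}(y,0)-y^2/r\big\}\le Cr.$$
After rescaling, with $\mu=\mathbb EF_J(0,0)$, we therefore have $|\mathbb EF_I(0,0)-\mu|I||\le C|I|\log(1/|I|)$. On the unit square at $z$, the suprema of $|R_I|$ and $|W_I|$ have $L^p$ norms at most $C_p|I|^{1-2/p}$ and $C_p\sqrt{|I|(1+|z|)}$. Apply (U) and sum $p$-th powers over $I$ to obtain (2.3).

For (a), let $I$ have halves $I',I''$, and let $d$ be the displacement of $\gamma$ from its chord over $I$ at the midpoint. Since $(F_I-F_{I'}-F_{I''})(\gamma)\le B$, (2.3) gives
$$2d^2/|I|\le B+3\Xi(1+2\|\gamma\|_\infty).$$
Summing the Faber–Schauder series gives the first claim. Under the extra hypothesis, $\|\gamma\|_\infty\le CM(M+\sqrt{B+\Xi(1+\|\gamma\|_\infty)})$, which gives the second.

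For (b), replace the first and last pieces of length $\eta$ of a geodesic, and use (a) and (2.3). ∎

Let $\Gamma$ be a discrete random variable with Shannon entropy $\operatorname{Ent}\Gamma$. Suppose that for each fixed $g$ the variables $V_k(g)$ are independent. Then
$$\mathbb E\sum_kV_k(\Gamma)\le\operatorname{Ent}\Gamma+\sup_g\sum_k\log\mathbb Ee^{V_k(g)}.\tag{2.4}$$
Indeed, if $P$ is the mass function of $\Gamma$, Jensen's inequality gives $\mathbb E\log(P(\Gamma)e^{\sum V_k(\Gamma)})\le\log\sum_gP(g)\,\mathbb Ee^{\sum V_k(g)}$.

**Lemma 4 (entropy).** *Let $\gamma$ be the geodesic on $[0,N]$ with zero end values, and let $\Gamma_r=(\lfloor\gamma(kr)/r\rfloor)_{0\le k\le N/r}$. Then $\operatorname{Ent}\Gamma_r\le CN/r$.*

*Proof.* For $|I|=2r$, let $n_I$ be the entry of $\Gamma_r$ at the midpoint of $I$ minus the sum of the entries of $\Gamma_{2r}$ at its ends. Given $\Gamma_{2r}$, the $n_I$ and one bit per endpoint determine $\Gamma_r$. Also $\operatorname{Ent}n_I\le C+2\mathbb E\log(2+|n_I|)$.

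By Lemma 3(a), $2+|n_I|\le C\Xi_I(\Gamma_{2r})$. Here $\Xi_I(g)$ is the variable $\Xi$ for $I$ after shearing by the chord with end values given by $2rg$. Applying (2.4) to $V_I=4\log(C\Xi_I)$ gives
$$\operatorname{Ent}\Gamma_r\le\tfrac32\operatorname{Ent}\Gamma_{2r}+CN/r.$$
Since $\operatorname{Ent}\Gamma_N=0$ and $3/2<2$, the claim follows by induction. ∎

## 3. Universality

**Theorem 3.** *For any sequence of $C_0$-admissible models indexed by $N\to\infty$,*
$$N^{-1}(R_{[0,N]}-R^0_{[0,N]})(Nx,Ny)\to0$$
*in probability, locally uniformly in $(x,y)$.*

*Proof.* Let $\gamma,\gamma^0$ be the geodesics of the two models on $[0,N]$ with zero end values.

**Step 1: the total loss is $O(N)$.** The sums $\Sigma_r=\sum_{|I|=r}F_I(\gamma^0)$ increase with $r$. Since $H^0(\gamma)\le H^0(\gamma^0)$,
$$\Sigma_N-\Sigma_1=H(\gamma)-H(\gamma^0)\le\sum_{|I|=1}\big(R_I(\gamma)-R_I(\gamma^0)\big).$$
Lemma 4 and (2.4), applied to suprema of $|R_I|$ over unit squares, give
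$$\mathbb E(\Sigma_N-\Sigma_1)\le CN.\tag{3.1}$$

**Step 2: disagreement at one scale costs $cN$.** Fix $\delta\in(0,1/8)$ and $K$. Let $|I|=r\ge K$ and let $\varphi$ be affine. Call $(I,\varphi)$ *discordant* if every $H^0$-geodesic $\pi$ on $I$ whose end values are within $\delta r$ of those of $\varphi$ satisfies
$$F_I(\pi)-\sum_{I'\subset I,\ |I'|=r/K}F_{I'}(\pi)\ge\delta r.\tag{3.2}$$
This event depends only on the strip over $I$. By (2.1), its probability $p_r$ does not depend on $I$ or $\varphi$.

We claim that there are $c,r_0,M$, depending only on $\delta,K,C_0$, such that
$$p_r\ge\delta\ \text{ and }\ r_0\le r\le N/M\quad\Longrightarrow\quad\mathbb E(\Sigma_r-\Sigma_{r/K})\ge cN.\tag{3.3}$$

Divide $[0,N]$ into blocks $J$ of length $\rho=Mr$, with $M$ a power of two. For $g\in\mathbb Z^2$, let $\varphi_g$ be the chord over $J$ with end values $\rho g$. Let $g_J$ be the pair of values of $\lfloor\gamma^0/\rho\rfloor$ at the ends of $J$. For given $J,g$, shear and rescale so that $J=[0,1]$ and $\varphi_g=0$.

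Consider the $M-2$ dyadic intervals $I\subset J$ of length $1/M$ that do not touch the ends of $J$. Let $J_1,J_2$ be the intervals of length $\eta\le1/(2M)$ adjacent to $I$. Put
$$V_I(s,y)=\frac B\eta\,1_{J_1\cup J_2}(s)\Big(1-\frac{|y|}\kappa\Big)_+,\qquad\kappa=\frac\delta{2M},\qquad\psi_I=\partial_yV_I.$$
Replacing $W$ by $W+\psi_I$ adds to $H^0(\pi)$ a constant plus the *bonus* $\int V_I(s,\pi(s))\,ds\in[0,2B]$.

Suppose that $g_J=g$, and that the variable $\Xi$ of the model $\xi=0$ on $J$ is at most $\Xi_0$. We show that for suitable $B,\eta$, depending only on $\delta,M,\Xi_0$, the shifted geodesic $\tilde\gamma^0$ is within $2\kappa$ of zero at both ends of $I$.

Partition $J$ by splitting exactly the dyadic ancestors of $J_1$ and $J_2$. There are at most four pieces of each length, and the two outer pieces have length at least $1/(2M)$. Let $\pi$ agree with $\gamma^0$ outside $J$, vanish at the inner partition points, and be an $H^0$-geodesic on each piece. By (2.3), its deficit is at most $B_0=C(M+\Xi_0)$, *whatever $\eta$ is*. Set $B=4B_0$.

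By Lemma 3(a), if $\eta$ is small then $|\pi|\le\kappa/4$ on $J_1\cup J_2$, so $\pi$ has bonus at least $3B/2$. Hence $\tilde\gamma^0$ has bonus at least $3B/2-B_0>B$. It therefore enters $(-\kappa,\kappa)$ during both $J_1$ and $J_2$. Its deficit for the unshifted noise is at most $2B$, so Lemma 3(a) bounds its Hölder norm on $J$ independently of $\eta$. Taking $\eta$ small proves the assertion. We take $r_0\ge K$ so large that the mesh is below $\eta$.

Call $(J,g)$ *good* if:

1. some $(I,\varphi_g)$ is discordant;
2. $\Xi\le\Xi_0$;
3. $|\int\psi_I\,dW|\le\Xi_1$ for all $I$.

Fix $\epsilon>0$. By independence of strips, condition 1 fails with probability at most $(1-\delta)^{M-2}$. Choose $M,\Xi_0$, then $B,\eta$, then $\Xi_1$, so that each fixed $(J,g)$ is good with probability at least $1-\epsilon$. Apply Lemma 4 and (2.4) to $\log(1/\epsilon)$ times the indicators of failure. For $\epsilon$ small in terms of $C_0$, this gives
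$$\sum_J\mathbb P\big((J,g_J)\text{ is good}\big)\ge\frac N{2\rho}.\tag{3.4}$$

Let $E_{I,g}$ be the event that $g_J=g$, that $(I,\varphi_g)$ is discordant, and that conditions 2 and 3 hold. Let $E'_{I,g}$ be the event that $(I,\varphi_g)$ is discordant and that, in the original units, $\gamma^0$ is within $\delta r$ of $\varphi_g$ at both ends of $I$.

Both events depend only on $W$ and the $\xi_k$ over $I$. The shift $\psi_I$ is supported outside the strip over $I$, and it maps $E_{I,g}$ into $E'_{I,g}$. By independence of strips and the Cameron–Martin formula,
$$\mathbb P(E'_{I,g})\ge e^{-\Xi_1-\|\psi_I\|_2^2/2}\,\mathbb P(E_{I,g})=c'\,\mathbb P(E_{I,g}).$$
Distinct chords $\varphi_g$ differ by at least $r/2$ at some end of $I$, so the events $E'_{I,g}$ are disjoint in $g$. On each of them, $I$ contributes at least $\delta r$ to $\Sigma_r-\Sigma_{r/K}$. Summing over $I,g$ and using (3.4) proves (3.3).

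By (3.1) and (3.3), the number of scales $r\le N$ with $p_r\ge\delta$ is bounded independently of $N$. A diagonal argument gives $\delta_N\to0$, $K_N\to\infty$ and scales $r=r_N\in[K_N,N]$ at which the discordance probability, with parameters $\delta_N,K_N$, tends to zero.

**Step 3: agreement at scale $r$.** Rescale $[0,r]$ to $[0,1]$. Let $\beta,\beta^0$ be the two geodesics there with zero end values, and let $\Delta=(F_{[0,1]}-F^0_{[0,1]})(0,0)$. We show that $\operatorname{Var}\Delta\to0$.

Fix $K$. With probability tending to one there is an $H^0$-geodesic $\pi$, with end values $o(1)$, for which the left side of (3.2) is $o(1)$. Move its end values to zero, and join its values at the times $k/K$ by geodesics of either model. By Lemma 3, the resulting path has deficit $o_P(1)$ in that model. Lemma 1 gives
$$\beta(k/K)-\beta^0(k/K)\to0\quad\text{in probability}.\tag{3.5}$$

Now resample the strip over one interval $I$ of length $1/K$, and mark the new objects with tildes. Then
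$$(\tilde F_I-F_I)(\beta)\le(\tilde F_{[0,1]}-F_{[0,1]})(0,0)\le(\tilde F_I-F_I)(\tilde\beta),\tag{3.6}$$
and likewise for $F^0$. The continuous Gaussian field $G=\sqrt K(\tilde W_I-W_I)$ has a law that does not depend on $K$ or $N$. By (U), both $\sqrt K(\tilde F_I-F_I)$ and $\sqrt K(\tilde F^0_I-F^0_I)$ differ from $G$ by at most $K^{-1/4}\Xi'(1+|x|+|y|)$, where $\Xi'$ has bounded moments. By Lemma 3(a), the suprema of all four geodesics have bounded moments.

Replace $\tilde\beta$ on $I$ by a geodesic of the original environment. By (3.6), the resulting path has deficit $O_P(K^{-1/2})$ in that environment. Lemma 1 gives $\tilde\beta-\beta=O_P(K^{-1/4})$ at the ends of $I$. The same holds for $\tilde\beta^0-\beta^0$.

Together with (3.5), (3.6) and the continuity of $G$, this shows that $\sqrt K(\tilde\Delta-\Delta)\to0$ in probability as $N\to\infty$ and then $K\to\infty$, uniformly in $I$. These variables are bounded in $L^4$, so the convergence holds in $L^2$. The Efron–Stein inequality over the $K$ strips gives $\operatorname{Var}\Delta\to0$.

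**Step 4: from $r$ to $N$.** Return to the original units. By Step 3, stationarity and Lemma 3(b),
$$V=r^{-1}\sup_{[0,r]^2}|R_{[0,r]}-R^0_{[0,r]}|\to0\quad\text{in probability}.$$
Since $\|V\|_*\le C$, we have $\mathbb Ee^{aV}\to1$ for every $a>0$. Lemma 4 and (2.4) give, for $\pi\in\{\gamma,\gamma^0\}$,
$$\mathbb E\sum_{|I|=r}|R_I-R_I^0|(\pi)\le\frac Na\big(C+\log\mathbb Ee^{aV}\big).$$
The left side is therefore $o(N)$. Moreover,
$$\sum_{|I|=r}(F_I-F^0_I)(\gamma^0)\le(F_{[0,N]}-F^0_{[0,N]})(0,0)\le\sum_{|I|=r}(F_I-F_I^0)(\gamma).$$
Thus the middle term is within $o(N)$ of a constant in $L^1$. This proves the theorem at $(0,0)$. Stationarity and Lemma 3(b) give locally uniform convergence. ∎

**Proof of Theorem 2.** For $N'\ge N$, the fields $F^{N'}_I$ with $|I|=1/N$ define a column model of mesh $1/N$. By Lemma 2 it is admissible with a fixed constant. Theorem 3 shows that the centered fields are Cauchy in probability, so they have limits $\mathcal F_I$.

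Geodesics are tight in $C^{1/2}$ by Lemma 3. Hence maximization over intermediate heights passes to the limit, and by Fatou's lemma the fields $(\mathcal F_I)_{|I|=\eta}$ form an admissible column model, uniformly in $\eta$. Lemma 1 for this model shows that the geodesics converge at all dyadic times. Tightness in $C^{1/2}$ makes the convergence uniform. ∎

By uniform integrability, $(\mu^0_{2N}-2\mu^0_N)/N$ converges to the expectation below. Summing over dyadic scales identifies it:
$$\mathbb E\max_y\{\mathcal F_{[0,1]}(0,y)+\mathcal F_{[1,2]}(y,0)\}=2\alpha\log2.\tag{3.7}$$

Fix $A$ and $M\in\mathbb R$, and let $Q(\pi)=\frac12\int_{-A}^A\pi^2$. Let $\pi_\eta$ maximize
$$\Psi_\eta(\pi)=\sum_{|I|=\eta}\mathcal F_I(\pi)-Q(\pi)$$
over polygons of mesh $\eta$ with $\pi(\pm A)=M$.

**Lemma 5.** *The limit $Z_A$ exists and is symmetric, and $\mathbb P(Z_1\ne0)>0$. As $\eta\to0$, $\pi_\eta(0)\Rightarrow Z_A+M/\cosh A$.*

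*Proof.* By the last claim of Lemma 1 we may take $M=0$. The $O_P$ bounds below hold as $N\to\infty$, uniformly in $\eta$.

The deficit of a maximizer of $H-Q$ is at most the value of $Q$ on the geodesic, which is $O_P(1)$. By Lemma 3(a), $\gamma_{N,A}$ and $\pi_\eta$ are $O_P(1)$ in $C^{1/2}$. The path joining the vertices of $\pi_\eta$ by geodesics of mesh $1/N$ also has deficit $O_P(1)$, so it obeys the same bound. Interpolating any of these paths at mesh $\eta$ changes $Q$ by $O_P(\sqrt\eta)$.

Comparing $\gamma_{N,A}$ with the joined path shows that its interpolant maximizes $\Psi_\eta$ up to $O_P(\sqrt\eta)$. Lemma 1 gives $\gamma_{N,A}(0)-\pi_\eta(0)=O_P(\eta^{1/4})$. Both therefore converge in probability to the same limit $Z_A$. Symmetry follows by reflection.

For $A=1$, repeat the forcing argument of Step 2 with one bump, over $[0,\eta]$, centered at height $1$ and with $\kappa=1/4$. On $\{\Xi\le\Xi_0\}$, a detour through $(0,1)$ and $(\eta,1)$ costs an amount of $H^0-Q$ bounded independently of $\eta$ and $N$. For large $B$ and small $\eta$, the shifted maximizer therefore collects a positive bonus. Its deficit is bounded independently of $\eta$, so it is within $1/2$ of height $1$ at time $0$. The Cameron–Martin formula gives $\mathbb P(\gamma_{N,1}(0)\ge1/2)\ge c$ for all large $N$. ∎

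## 4. Monotone curves in Poisson noise

Let $\Pi$ be a unit-rate Poisson process of points $z=(s_z,y_z)$ with i.i.d. marks $\varepsilon_z$ as in (A1). In this section *paths* are 1-Lipschitz functions. Define
$$S_I(\gamma)=\sum_{s_z\in I}\varepsilon_z\chi_\gamma(z),$$
and let $T_I(x,y)$ be its maximum over paths with end values $x,y$. Only end values with $|x-y|\le|I|$ are considered. Deficits, written $\operatorname{def}$, and geodesics are defined as before. Put $\bar T=T-\mathbb ET$.

**Comparison.** We have $S(\gamma\vee\beta)+S(\gamma\wedge\beta)=S(\gamma)+S(\beta)$. So if the end values of $\gamma$ are at most those of $\beta$, then
$$\operatorname{def}(\gamma\vee\beta)+\operatorname{def}(\gamma\wedge\beta)=\operatorname{def}(\gamma)+\operatorname{def}(\beta).\tag{4.1}$$
The same identity for $S$ shows that $T_I$ is supermodular.

Write $\nabla_zG=G(\Pi)-G(\Pi\setminus z)$. Then $|\nabla_zT_I|\le|\varepsilon_z|$, and $\varepsilon_z\nabla_zT_I(x,y)$ is nondecreasing in $x$ and $y$. To see the latter, take the maximum and minimum of a geodesic for $\Pi$ and a geodesic for $\Pi\setminus z$.

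**Symmetry.** The boosts $(s,y)\mapsto(s\cosh\phi+y\sinh\phi,\ y\cosh\phi+s\sinh\phi)$ preserve area and the class of paths. Hence the law of $T_I(x,y)$ minus the value of $S_I$ on the chord depends only on the *length* $\ell=\sqrt{|I|^2-(y-x)^2}$. Write $\mathbb ET_I(x,y)=m(\ell)=\ell j(\ell)$. The function $m$ is nonnegative and superadditive.

We use one external estimate, Shor's lower bound for up-right matching [14]. It says that for two independent uniform samples of size $n$ in a square, the expected maximal difference of their counts over lower sets is at least $c\sqrt n(\log n)^{3/4}$. Paths from $(0,0)$ to $(\ell,0)$ bound the lower sets $D$ of a square of area $\ell^2/2$. Complementation and reflection give $\mathbb E\sup_D|\sum_D\varepsilon_z|\le2m(\ell)$. Symmetrization and contraction therefore give
$$j(\ell)\ge c(\log\ell)^{3/4}\qquad\text{for large }\ell.\tag{4.2}$$

**Lemma 6.** *Let $(G_u)$, indexed by a real interval, be functionals of $\Pi$ in a bounded region, each bounded by $C\sum|\varepsilon_z|$. Suppose that $u\mapsto\varepsilon_z\nabla_zG_u$ is nondecreasing for each $z$. With $v_z=\sup_u|\nabla_zG_u|$ and $p\ge2$,*
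$$\Big\|\sup_u|G_u-\mathbb EG_u|\Big\|_p\le C\sqrt p\,\Big\|\Big(\sum v_z^2\Big)^{1/2}\Big\|_p+C_p\Big\|\Big(\sum v_z^p\Big)^{1/p}\Big\|_p .$$

*Proof.* Form $\Pi_t$ by retaining each point with probability $t$ and adding an independent Poisson process of rate $1-t$. Let $\omega_z$ indicate that $z\in\Pi_t$ was retained. Differentiating $\mathbb E[G(\Pi_t)\mid\Pi]$ and using Mecke's formula gives
$$G-\mathbb EG=\int_0^1\mathbb E\Big[\sum_{z\in\Pi_t}(\omega_z-t)\nabla_zG(\Pi_t)\ \Big|\ \Pi\Big]\frac{dt}{t(1-t)}.$$
The process $\Pi_t$ has the law of $\Pi$. Given $\Pi_t$, the $\omega_z$ are i.i.d. Bernoulli$(t)$. By Jensen's inequality and symmetry in $t$, it suffices to bound the supremum of the inner sum for $t\le1/2$.

A coordinatewise monotone curve with envelope $v$ can be covered by $C\epsilon^{-2}$ Euclidean balls of radius $\epsilon|v|$. Indeed, squared distances are at most $2\sum v_z|\text{increment}_z|$, which is additive along the curve with total at most $4|v|^2$. Symmetrization and Dudley's inequality thus bound the $L^p$ norm by $C\sqrt p\,\|(\sum\omega_zv_z^2)^{1/2}\|_p$.

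Given $\Pi_t$, Rosenthal's inequality for nonnegative summands gives
$$\Big\|\sum\omega_zv_z^2\Big\|_{p/2}\le2t\sum v_z^2+C_p\Big(t\sum v_z^p\Big)^{2/p}.$$
Both resulting terms are integrable against $dt/t$. ∎

**Lemma 7.** *Put $\theta=(\log\ell)^{-1/2}$, $\mathsf h=\theta\ell$ and $\mathsf e=\theta^{1/2}\ell$. For $p\ge8$, $\ell\ge\ell_0(p)$ and $t\ge1$, the following hold, with $c,C$ independent of $p$.*

*(a) If $|I|\le\ell$ and $|x|\le t\mathsf h$, then $\|\sup_{|y|\le t\mathsf h}|\bar T_I(x,y)|\|_p\le Cp^{2/3}\sqrt t\,\mathsf e$. The same holds with the ends exchanged.*

*(b) If $s+s'\le\ell$, then $0\le m(s+s')-m(s)-m(s')\le C\min(\mathsf e,\sqrt{ss'})$.*

*(c) Outside an event of probability $C_pt^{-p}$, every path on $[0,\ell]$ with end values at most $0$ and deficit at most $ct^2\mathsf e$ stays below $t\mathsf h$. The corresponding lower bound also holds.*

*(d) $j(\ell)\asymp\theta^{-3/2}$. Also $j(\ell')/j(\ell)\to1$ when $\ell\to\infty$ and $|\log(\ell'/\ell)|=O(\log\log\ell)$.*

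*Proof.* Define
$$u=\mathsf e^{-1}\sup_{|I|\le\ell}\Big\|\Big(\sum_z(\nabla_zT_I(0,0))^2\Big)^{1/2}\Big\|_p<\infty .$$
For the family in (a), monotonicity bounds $v_z$ by the larger of $|\nabla_zT_I(t\mathsf h,t\mathsf h)|$ and $|\nabla_zT_I(-t\mathsf h,-t\mathsf h)|$. Each of these two functionals is a translate of $T_I(0,0)$ plus a signed sum over a rectangle of area at most $t\mathsf e^2$. The last term in Lemma 6 is at most $C_p(t\ell^2)^{1/p}$, which is negligible. So the norm in (a) is at most $C\sqrt p(u+\sqrt t)\mathsf e$.

Consider paths on $[0,s+s']$ with zero end values. If $|y|\ge t\mathsf h$, superadditivity and (4.2) give
$$m(s)+m(s')-\mathbb E\big[T_{[0,s]}(0,y)+T_{[s,s+s']}(y,0)\big]\ge m\big(y^2/(2\ell)\big)\ge2c_0t^2\mathsf e.$$
Let $U_t$ be the supremum of $|\bar T_{[0,s]}(0,y)|+|\bar T_{[s,s+s']}(y,0)|$ over $|y|\le2t\mathsf h$. A path with deficit at most $c_0t^2\mathsf e$ and $t\mathsf h\le|\gamma(s)|\le2t\mathsf h$ forces $2U_t\ge c_0t^2\mathsf e$. Such a path therefore exists with probability at most
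$$\big(C\sqrt p\,(u+\sqrt t)/t^2\big)^p.\tag{4.3}$$
Let $\zeta(s)$ be the supremum of $|\gamma(s)|$ over paths with deficit at most $c_0\mathsf e$. Summing (4.3) over $t=2^ip^{1/3}$, $i\ge0$, gives $\|\zeta(s)\|_p\le C(p^{1/3}+p^{1/6}u)\mathsf h$.

Tile $[0,\ell]\times[-\ell,\ell]$ by squares of side $\sqrt\ell$. Except with probability smaller than every power of $1/\ell$, each square has $\sum\varepsilon_z^2\le2\ell$. On this event, a geodesic for $\Pi\setminus z$ has deficit at most $|\varepsilon_z|\le c_0\mathsf e$. So $\nabla_zT_I(0,0)=0$ unless $|y_z|\le\zeta(s_z)$. As $\zeta$ is 1-Lipschitz,
$$\sum_z(\nabla_zT_I(0,0))^2\le C\int\zeta+C\ell^{3/2}.$$
Hence $u^2\le C(p^{1/3}+p^{1/6}u)$, so $u\le Cp^{1/6}$. This proves (a).

The difference in (b) is at most $\mathbb EU_1+\sum_{t=1,2,4,\dots}\mathbb E(U_t-2c_0t^2\mathsf e)_+\le C\mathsf e$. For the other bound, assume $s'\le s$, and let
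$$G_y=T_{[0,s]}(0,y)-T_{[0,s]}(0,-s'),\qquad|y|\le s'.$$
Then $v_z^2\le2\varepsilon_z\nabla_zG_{s'}$. The chords to $(s,\pm s')$ are related by a boost, so $\mathbb E\sum\varepsilon_z\nabla_zG_{s'}$ equals the area $ss'$ between them. Lemma 6 with $p=2$ gives $\mathbb E\sup_y|G_y-\mathbb EG_y|\le C\sqrt{ss'}$. It also gives $\mathbb E\sup_y|\bar T_{[s,s+s']}(y,0)|\le Cs'$. Maximizing over the height at time $s$ proves (b).

For (c) we may assume that $t$ is large. Use the levels $y_i=\frac12t\mathsf h(1-2^{-i/2})$. Suppose that $\gamma\le y_i$ at both ends of a dyadic subinterval of length $2^{-i}\ell\ge\mathsf h$. By (4.1), its maximum with a geodesic having end values $y_i$ has deficit at most $ct^2\mathsf e$. Apply (4.3) at this length, summed over parameters from $c't2^{i/2}$ upwards. Outside an event of probability $C_p(t2^{i/2})^{-p}$, every such path is at most $y_{i+1}$ at the midpoint. Sum over the $2^i$ intervals and over $i$. Below length $\mathsf h$, use the Lipschitz property.

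Finally, (b) gives $0\le j(2\ell)-j(\ell)\le C(\log\ell)^{-1/4}$. With (4.2), this gives $j\asymp\theta^{-3/2}$, and gives the ratio statement for dyadic ratios. For other ratios use superadditivity in the form $j(\ell')\ge(1-\ell''/\ell')j(\ell'')$, with $\ell''=2^{k}\ell\asymp\ell'/\log\ell$ for an integer $k$. Then exchange $\ell$ and $\ell'$. ∎

For large $w$, measure time in units $w$, height in units $h=j(w)^{-2/3}w$, and action in units $\sqrt{wh}=j(w)h^2/w$. We call these *$w$-units*. The last two are comparable to $\mathsf h$ and $\mathsf e$ at $\ell=w$. Put
$$T^w_I(x,y)=\frac{T_{wI}(hx,hy)-m(w|I|)}{\sqrt{wh}}.$$

**Proposition 8.** *As $w\to\infty$,*
$$T_I^w\Rightarrow\mathcal F_I\tag{4.4}$$
*locally uniformly, and jointly for finitely many non-overlapping dyadic intervals. Moreover,*
$$j(w)\sim\big(\tfrac43\alpha\log w\big)^{3/4}.\tag{4.5}$$

*Proof.* **Means and moments.** If $\ell\asymp w$ and $\tau=O(\theta^2w)$, Lemma 7(b,d) gives
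$$m(\ell)-m(\ell-\tau)=m(\tau)+O(\theta w)=j(w)\tau+o(\sqrt{wh}).$$
For $\tau\le\theta^3w$ the last equality holds because both terms are negligible. Hence $\mathbb ET_I^w(x,y)\to-(y-x)^2/(2|I|)$ locally uniformly.

Take a square of side $|I|$ in $[-M,M]^2$. By supermodularity, every mixed difference of $T_I^w$ inside it lies between zero and the mixed difference across the whole square. The latter has mean $|I|+o(1)$. Applying Lemma 7(a) on the edges gives
$$\limsup_{w\to\infty}\Big\|\sup_{\rm square}\Big|T^w_I+\frac{(y-x)^2}{2|I|}\Big|\Big\|_p\le Cp^{2/3}\sqrt{M|I|}.\tag{4.6}$$

**Tightness.** By Lemma 7(c), with probability close to one all geodesics with end values in $[-M,M]$ stay in a fixed interval $[-M',M']$. Split off pieces of length $\eta$ at both ends of $I$. By (4.6), their actions differ from parabolas, uniformly on $[-M',M']^2$, by $O(\eta^{1/4})$ in $L^8$ as $w\to\infty$. Replacing them by parabolas makes the maximum Lipschitz in $(x,y)$ with a deterministic constant. Thus $T_I^w$ is asymptotically equicontinuous.

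**Subsequential limits are column models.** By the central limit theorem, the normalized chord sums converge to $W_{[0,1]}$ in finite-dimensional law. Let $F$ be a joint subsequential limit of $T^w_{[0,1]}$, and set $\xi_0=F-W_{[0,1]}+(y-x)^2/2$. Extend the chord field to white noise on the strip by conditional sampling, and take independent copies for the other strips.

We check the invariance condition at $z=(a,a')$. Apply the boost with $\sinh\phi=h(a'-a)/w$, followed by a vertical translation by $ha$. It maps $(0,hx)$ and $(w,hy)$ to within $O(\theta^2w)$ of $(0,h(a+x))$ and $(w,h(a'+y))$. Slide the images along their chord to the times $0$ and $w$.

The nonnegative gain from joining collinear segments of lengths $\ell$ and $\tau\le\ell$ has mean $O(\sqrt{\ell\tau})$ by Lemma 7(b). The excess of the short segment over its chord sum has standard deviation $O(\tau)$ by Lemma 6. So sliding changes the centered excess of $T$ over the chord sum by $O(\theta w)=o(\sqrt{wh})$ in $L^1$. The remaining height errors are $o(h)$, and are negligible by equicontinuity. The regions between chords are changed by area $o(wh)$. This proves the required joint invariance.

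**Identification.** Along the subsequence, independence of strips and tightness of geodesics show that $T^w_{[0,N]}$ converges to the centered field $F_{[0,N]}-\mu_N$ of this column model. The centering passes to the limit by (4.6). The same bound shows that the model is admissible, with a constant that does not depend on the subsequence.

Given $w_n\to\infty$, choose a subsequence along which $w_n/N$ produces such a model for every $N$. By Lemma 7(d), $T^{w_n}_{[0,1]}$ then converges to a law which, for every $N$, is that of $N^{-1}(F_{[0,N]}(N\cdot,N\cdot)-\mu_N)$ in the corresponding model. Theorems 2 and 3 identify it as the law of $\mathcal F_{[0,1]}$. Scaling and independence give (4.4).

Finally,
$$\max_y\{T^w_{[0,1]}(0,y)+T^w_{[1,2]}(y,0)\}=T^w_{[0,2]}(0,0)+\frac{m(2w)-2m(w)}{\sqrt{wh}}$$
is bounded in $L^2$. Taking means and using (3.7) gives $j(2w)-j(w)\sim\alpha(\log2)j(w)^{-1/3}$. Therefore $j(2w)^{4/3}-j(w)^{4/3}\to\frac43\alpha\log2$, which gives (4.5). ∎

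**Lemma 9.** *Work in $w$-units with $w\to\infty$, and let $\kappa_w\to1$. Suppose that $\beta$ maximizes $S-\kappa_wQ$ up to $o_P(1)$ among paths on $[-A,A]$ with both end values $M$. Then $\beta(0)\Rightarrow Z_A+M/\cosh A$.*

*Proof.* Comparison with a geodesic shows that $\operatorname{def}(\beta)=O_P(1)$. By Lemma 7(c), $\|\beta\|_\infty=O_P(1)$. Fix $\eta$, and couple so that (4.4) holds in probability for all intervals of length $\eta$ in $[-A,A]$. The interpolant of $\beta$ at mesh $\eta$ has deficit $O_P(1)$ in the column model $\mathcal F$. By Lemma 3(a) it is $O_P(1)$ in $C^{1/2}$, uniformly in $\eta$, as is $\pi_\eta$.

Fix $B\ge1$. Apply Lemma 7(c) with $t\asymp\sqrt{B/\eta}$ to each mesh interval and each level of $\eta\mathbb Z$ in a bounded range. Outside an event of limiting probability $O(\eta^2)$, every path on a mesh interval with deficit at most $B$ and end values in that range stays within $C\sqrt{B\eta}$ of the interval spanned by its end values.

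Thus interpolation changes $Q$ by $O_P(\sqrt\eta)$, both for $\beta$ and for the path joining the vertices of $\pi_\eta$ by Poisson geodesics. Comparing these two paths shows that the interpolant of $\beta$ maximizes $\Psi_\eta$ up to $O_P(\sqrt\eta)$. Lemma 1 gives $\beta(0)-\pi_\eta(0)=O_P(\eta^{1/4})$. Now apply Lemma 5. ∎

## 5. Proof of Theorem 1

The LSE residuals have nonnegative sum over every lower set, and zero sum over $\{\hat f_n\le c\}$. Consequently
$$\{\hat f_n\le c\}\ \text{ maximizes }\ \sum_{X_i\in D}(c-Y_i)\ \text{ over lower sets }D.\tag{5.1}$$

Let $\mathcal R$ be an axis-parallel rectangle, and consider a marked Poisson process of intensity at most $u/|\mathcal R|$, where $u\ge2$. Then
$$\mathbb E\sup_D\Big|\sum_{X_i\in D\cap\mathcal R}\varepsilon_i\Big|\le C\sqrt u\log u.\tag{5.2}$$
For constant intensity this follows from Lemma 7(d). Deleting points can only decrease the expectation, by Jensen's inequality. For the same reason (5.2) holds for the sample with $u=Cn|\mathcal R|$, since a Poisson$(n)$ variable is at least $n$ with probability bounded below.

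### Step 1: a crude bound

Let $r=n^{-1/4}$. For deterministic $x$ with $|x-x_0|=O(r\log^5n)$, we claim that
$$\hat f_n(x)-f(x)=O_P(r\log^2n).\tag{5.3}$$
Put $x'=x+(r,r)$. For $c<\hat f_n(x)$, let $V=\{\hat f_n>c\}\cap[0,x']$, which contains $[x,x']$. By (5.1),
$$(c-f(x'))\,\#\{i:X_i\in V\}\le\sigma\sum_{X_i\in V}\varepsilon_i .$$
The set $V$ is a union of rectangles with upper corner $x'$. Let the supremum of their areas lie in $[v,2v]$, where $v\ge r^2/2$ is dyadic.

Then $V$ contains such a rectangle with dyadic sides and area at least $v/8$. There are $O(\log^2n)$ candidates in all. With probability tending to one, each contains at least $c'n$ times its area in sample points.

Also, $V$ lies in $\{z\in[0,x']:(x_1'-z_1)(x_2'-z_2)\le2v\}$. This set is covered by $O(\log n)$ disjoint deterministic rectangles of area at most $4v$. By (5.2),
$$\hat f_n(x)\le f(x')+O_P\Big(\sum_v\frac{\log^2n}{\sqrt{nv}}\Big)\le f(x)+O_P(r\log^2n).$$
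The lower bound is symmetric.

### Step 2: reduction to the Poisson problem

Write $\Delta=x-x_0$ and $k=(nq(x_0)/(2b_1b_2))^{1/2}$. Use the coordinates
$$s=k(b_1\Delta_1-b_2\Delta_2),\qquad y=k(b_1\Delta_1+b_2\Delta_2).$$
Lower sets become subgraphs of 1-Lipschitz functions, and the sample has intensity $q(x)/q(x_0)$. With $\lambda=1/(\sigma k)$, the linear part of $(f-f(x_0))/\sigma$ is $\lambda y$. Set
$$w=\lambda^{-1/2}\big(\tfrac\alpha3\log n\big)^{3/8},\qquad h=j(w)^{-2/3}w.$$
By (4.5), $\kappa_n:=\lambda w^2/j(w)\to1$ and
$$\sigma\lambda h\sim\Big(\frac{2\sigma^2b_1b_2}{nq(x_0)}\Big)^{1/4}\Big(\frac{\alpha\log n}3\Big)^{-1/8}.\tag{5.4}$$

Fix $t\in\mathbb R$, and consider the boundary curve of the lower set of $\mathbb R^2$ generated by $D_t=\{\hat f_n\le f(x_0)+\sigma\lambda ht\}$. After an arbitrarily small 1-Lipschitz perturbation, the sample points strictly below it are exactly those in $D_t$. Put $L=n^{1/4}\log^5n$. By (5.3), at any deterministic time in $[-L,L]$ the curve has absolute height at most $n^{1/4}\log^{5/2}n$ with probability tending to one. So the curve, and all competitors agreeing with it at $\pm L$, lie in the window $[-L,L]\times[-3L,3L]$.

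In this window, couple the sample with $\Pi$, whose marks have the law of $-\varepsilon_1$. Poissonization adds or removes $O_P(L^2/\sqrt n)$ points. Making the intensity constant adds and removes Poisson processes of intensity $O((L/\sqrt n)^\nu)$. Uniformly over paths in the window, the criterion (5.1) divided by $\sigma$ then equals
$$\text{const}+S(\gamma)-\frac\lambda2\int(\gamma-ht)^2+O_P(n^{1/4-\nu/9}).$$
Indeed, up to powers of $\log n$, the errors are:

* $n^{1/4-\nu/4}$ from the nonlinearity of $f$ and the drift at mismatched points;
* $n^{1/4-\nu/8}$ from the noise at mismatched points, by (5.2);
* $\lambda L^{5/2}$, that is $n^{1/8}$, from replacing the drift sum by its integral. To see this, tile by squares of side $\sqrt L$. A path meets $O(\sqrt L)$ of them.

Pass to $w$-units, measure height from the level $ht$, and call the curve $\gamma_n$. It maximizes
$$S(\gamma)-\frac{\kappa_n}2\int\gamma^2\tag{5.5}$$
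on the window, given its end values, up to an error $\epsilon_n=o_P(1)$. The same then holds on every subinterval, with the same $\epsilon_n$. Moreover,
$$\{\gamma_n(0)>-t+o(1)\}\subset\{x_0\in D_t\}\subset\{\gamma_n(0)\ge-t-o(1)\}.\tag{5.6}$$
At any deterministic time in the window, $|\gamma_n|\le\log^3n$ with probability tending to one.

### Step 3: tightness

Let $C\le Y\le4\log^3n$ and $a=Y^{9/10}$. We claim that, when $\epsilon_n\le1$ and outside an event of probability $C/Y$,
$$\gamma_n(\pm a)\le Y\quad\Longrightarrow\quad\gamma_n\le Y/4\ \text{ on }[-a/2,a/2].\tag{5.7}$$

Let $\beta$ join $(-a,Y)$, $(-3a/4,Y/8)$, $(3a/4,Y/8)$ and $(a,Y)$ by geodesics. This is possible because the chord slopes in the original units are $O(\theta Y^{1/10})=o(1)$. Lemma 7(b,d) gives
$$\mathbb E\operatorname{def}(\beta)\le C(a+Y^2/a).$$
By Lemma 7(c) with $p=10$, outside an event of probability $C/Y$ we have $\beta\ge0$ everywhere and $\beta\le Y/6$ on the middle piece.

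Comparing $\gamma_n$ with $\gamma_n\wedge\beta$ in (5.5) gives
$$\frac{\kappa_n}2\int_{\gamma_n>\beta}(\gamma_n^2-\beta^2)\le S(\gamma_n\vee\beta)-S(\beta)+\epsilon_n\le\operatorname{def}(\beta)+1.$$
If $\gamma_n>Y/5$ throughout $[a/2,3a/4]$, the left side is at least $cY^2a$. By Markov's inequality this has probability at most $C/Y$. The same holds on $[-3a/4,-a/2]$. So we may assume that $\gamma_n\le Y/5$ at times $s_-$ and $s_+$ in these two intervals.

Let $\beta'$ be a geodesic on $[-a,a]$ with both end values $0.22Y$. By Lemma 7(c), outside an event of probability $C/Y$ every path with these end values and deficit at most $1$ stays in $[0.21Y,0.23Y]$. On $[s_-,s_+]$, replacing $\gamma_n$ by $\gamma_n\wedge\beta'$ does not increase the integral in (5.5), so it increases $S$ by at most $1$. Hence replacing $\beta'$ by $\beta'\vee\gamma_n$ on that interval gives a path of deficit at most $1$. Thus $\gamma_n\le0.23Y$ there, which proves (5.7).

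Since $(Y/4)^{9/10}\le a/2$, we can iterate (5.7) downward from a value $Y\ge\log^3n$. The argument also works from below, and centered at any fixed time $s$. Summing the probabilities gives
$$\limsup_n\mathbb P(|\gamma_n(s)|>M)\le C/M,\tag{5.8}$$
with $C$ independent of $s$.

### Step 4: the limit

Fix $A$ and $M>0$. Let $\beta$ maximize (5.5) up to $o(1)$ on $[-A,A]$ with both end values $M$. The functional (5.5), like $S$, has the same total on $\gamma_n\vee\beta$ and $\gamma_n\wedge\beta$ as on $\gamma_n$ and $\beta$. So on the event $\gamma_n(\pm A)\le M$, the path $\gamma_n\vee\beta$ also maximizes it up to $o_P(1)$ with end values $M$. Off this event, use $\beta$ itself. Lemma 9 gives
$$\limsup_n\mathbb P(\gamma_n(0)\ge z)\le\mathbb P\Big(Z_A+\frac M{\cosh A}\ge z\Big)+\limsup_n\mathbb P\Big(\max_\pm\gamma_n(\pm A)>M\Big).\tag{5.9}$$
The analogous inequality holds for the lower tail.

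Take $M=e^{A/2}$. By (5.8), the Lévy distance between the laws of $\gamma_n(0)$ and $Z_A$ has limit superior at most $Ce^{-A/2}$. The laws of $Z_A$ are therefore Cauchy. Their limit $Z$ is symmetric, and $\gamma_n(0)\Rightarrow Z$. By (5.6), at continuity points $t$,
$$\mathbb P\big(\hat f_n(x_0)-f(x_0)\le\sigma\lambda ht\big)\to\mathbb P(Z\ge-t)=\mathbb P(Z\le t).$$
With (5.4), this is the asserted convergence.

Finally, suppose that $Z$ is degenerate. Then $Z=0$ by symmetry. The argument above, centered at $\pm1$, gives $\gamma_n(\pm1)\to0$ in probability. Apply (5.9) with $A=1$, any $M>0$, and $z=-M$. This gives $Z_1\ge-2M$ a.s. Letting $M\to0$ and using symmetry gives $Z_1=0$, contradicting Lemma 5. ∎

## References

1. D. Anevski, V. Pastukhov. The asymptotic distribution of the isotonic regression estimator over a general countable pre-ordered set. *Electron. J. Stat.* 12 (2018).
2. P. Bagchi, S. S. Dhar. A study on the least square estimator of multiple isotonic regression function. SFB 823 Discussion Paper 5/2018.
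3. H. D. Brunk. Estimation of isotonic regression. In *Nonparametric Techniques in Statistical Inference*, Cambridge Univ. Press, 1970.
4. S. Chatterjee, A. Guntuboyina, B. Sen. On matrix estimation under monotonicity constraints. *Bernoulli* 24 (2018).
5. X. Cheng, F. Otto, M. Palmieri. Asymptotics of a planar isoperimetric problem with a white-noise volume term. arXiv:2609.08726.
6. B. Dembin, D. Elboim, D. Hadas, R. Peled. Minimal surfaces in random environment. Preprint, 2024.
7. B. Dembin, D. Elboim, R. Peled. Minimal surfaces in strongly correlated random environments. arXiv:2504.10379.
8. E. Gwynne, J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. *Invent. Math.* 223 (2021).
9. Q. Han, T. Wang, S. Chatterjee, R. J. Samworth. Isotonic regression in general dimensions. *Ann. Statist.* 47 (2019).
10. Q. Han, C.-H. Zhang. Limit distribution theory for block estimators in multiple isotonic regression. *Ann. Statist.* 48 (2020).
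11. P. Ivanisvili, R. van Handel, A. Volberg. Rademacher type and Enflo type coincide. *Ann. of Math.* 192 (2020).
12. F. Otto, M. Palmieri. Quantitative homogenization of the maximal action of curves in a Brownian potential. arXiv:2604.27519.
13. F. Otto, M. Palmieri, C. Wagner. On minimizing curves in a Brownian potential. arXiv:2503.12471.
14. P. W. Shor. The average-case analysis of some on-line algorithms for bin packing. *Combinatorica* 6 (1986).
15. J. van den Berg, H. Kesten. Inequalities for the time constant in first-passage percolation. *Ann. Appl. Probab.* 3 (1993).
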